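\documentclass[reqno,oneside,12pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{que}{Question}[section]
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\Q{\mathbf{Q}}
\def\Qb{\overline{\mathbf{Q}}}
\def\Z{\mathbf{Z}}
\def\F{\mathbf{F}}
\def\k{\mathbf{k}}
\def\A{\mathbb{A}}
\def\T{\mathcal{T}}
\def\Aut{{\sf Aut}}
\def\id{{\rm id}}
\def\dd{{\rm d}}
\def\inn{{\rm in}}
\def\out{{\rm out}}
\numberwithin{equation}{section}

\begin{document}

\title[Orbits of plane automorphism groups modulo primes]{Orbits of automorphism groups of the affine plane modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

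\begin{abstract}
We prove strong approximation modulo all large primes for groups of plane polynomial automorphisms with a loxodromic element and an elliptic element of infinite order. We also bound the number of orbits modulo $p$, uniformly in $p$, for purely loxodromic groups of critical exponent greater than $1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Automorphisms of the plane}
For a ring $A$, let $\Aut(\A^2_A)$ be the group of polynomial automorphisms of the plane that have coefficients in $A$, together with their inverses. In characteristic $0$, an automorphism $g$ is \emph{elliptic} if $\deg(g^n)$ is bounded. Otherwise $\deg(g^n)$ grows exponentially, and $g$ is \emph{loxodromic} (see~\cite{FM}).

A subgroup $\Gamma$ of $\Aut(\A^2_\Z)$ permutes the finite set $\A^2(\F_p)$ for every prime $p$. If $Z\subset\A^2(\Qb)$ is finite and Galois invariant, $Z(\F_p)$ denotes the set of $\F_p$-points of its Zariski closure in $\A^2_\Z$. For large $p$, this set has at most $|Z|$ elements.

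\subsection{Critical exponents}
The \emph{critical exponent} of $\Gamma$ is
\begin{equation}
\delta(\Gamma)=\limsup_{R\to+\infty}\frac{\log\left|\{\gamma\in\Gamma\;;\;\deg(\gamma)\leq R\}\right|}{\log R}\in[0,+\infty].
\end{equation}
It is invariant under conjugacy, and it is infinite when $\Gamma$ contains an elliptic element of infinite order.

It may also exceed $1$ when there is no such element. Take $r$ affine conjugates of H\'enon maps of degree $D$, and suppose that these maps and their inverses have $2r$ distinct indeterminacy points at infinity. A reduced word of length $k$ then has degree $D^k$. So they generate a free group $\Gamma$ whose nontrivial elements are all loxodromic, and $\delta(\Gamma)=\log(2r-1)/\log D$.

\subsection{Orbits modulo $p$}
The main result of this article is the following.

\begin{thmA}
Let $\Gamma$ be a subgroup of $\Aut(\A^2_\Z)$ that contains a loxodromic element and satisfies $\delta(\Gamma)>1$. Then,
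\begin{enumerate}[\rm(1)]
\item the number of $\Gamma$-orbits in $\A^2(\F_p)$ is bounded independently of $p$;
\item for every large prime $p$, this number is at most $1+\kappa$, where $\kappa$ is the dimension of the space of $\Gamma$-invariant linear forms on $\Q[x,y]$;
\item if $\Gamma$ contains an elliptic element of infinite order, the set $Z$ of points of $\A^2(\Qb)$ with a finite orbit is finite, and $\Gamma$ acts transitively on $\A^2(\F_p)\setminus Z(\F_p)$ for every large prime $p$.
\end{enumerate}
\end{thmA}

Assertion~(3) is lifted to $\A^2(\Z_p)$, away from primes of Wieferich type, in Theorem~C (Section~\ref{par:padic}). Theorem~D (Section~\ref{par:henon}) determines the orbits modulo every prime for an explicit purely loxodromic group.

The motivation comes from the last section of the article~\cite{CJ} of Serge Cantat and Seung uk Jang. They ask whether the number of orbit closures of a non-elementary group in $\A^2(\Z_p)$ is bounded independently of $p$, and they report numerical evidence modulo $p$ in two cases that they leave open. The first is the group generated by a hyperbolic matrix and a loxodromic automorphism. It is settled by Assertion~(3), which applies to all the subgroups of $\Aut(\A^2_\Z)$ that satisfy the hypotheses of their main theorem. The second is a group generated by two H\'enon maps, and it is settled by Theorem~D. We do not answer their question in full: Section~\ref{par:open} lists what remains.

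For linear groups, strong approximation is a theorem of Matthews, Vaserstein and Weisfeiler~\cite{MVW}. Non-linear versions are known for Markov surfaces, by the work of Bourgain, Gamburd and Sarnak~\cite{BGS} and of Chen~\cite{Chen} (see also~\cite{KN, Martin2}), and for groups generated by polynomial transvections, by the work of Caprace and Kassabov~\cite{CK}. These non-linear results rely on elements that preserve a fibration and have long orbits on its fibers. A purely loxodromic group has no such element, and the order of a hyperbolic matrix modulo $p$ is only known to be at least a constant times $\log p$. Instead, we write a function on $\A^2(\F_p)$ as a polynomial and follow its Newton polygon along a tree of coordinate systems. When the group grows fast enough, the degree of the function cannot stay constant, unless it is almost minimal or almost maximal (Theorem~B). In the almost maximal case we test invariant sets against polynomials, an idea that Daniel Martin used for Markov surfaces in~\cite{Martin2}.

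\section{The tree of weights}

In this section we describe a refinement of the Bass--Serre tree of $\Aut(\A^2)$. It is a simplicial version of the tree of monomial valuations considered by Lamy and Przytycki in~\cite{LP}.

\subsection{Charts and nodes}\label{par:nodes}
Let $\k$ be a field. A \emph{chart} is a pair $(x,y)$ of generators of the $\k$-algebra of regular functions on $\A^2_\k$. A chart and an integer $t\geq1$ define a \emph{node} $(x,y;t)$ of \emph{weight} $t$, with the following identifications. Two charts define the same node of weight $1$ when they differ by an affine transformation. They define the same node of weight $t\geq2$ when they differ by
\begin{equation}\label{eq:change}
(x,y)\mapsto(\alpha x+\beta,\ \alpha' y+P(x)),\qquad \alpha\alpha'\neq0,\quad \deg P\leq t.
\end{equation}
Joining $(x,y;t)$ to $(x,y;t+1)$ for every chart and every $t\geq 1$, we get a graph $\T_\k$. Two charts define the same edge between the weights $t$ and $t+1$ exactly when they differ by~\eqref{eq:change}. The neighbors of $(x,y;t)$ are $(x,y;t+1)$ and the nodes
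\begin{equation}\label{eq:neighbors}
(x,y-sx^t;t-1)\ \text{ if } t\geq2,\qquad (y-sx,x;2)\ \text{ if } t=1,
\end{equation}
where $s$ runs over $\k$. They are pairwise distinct.

\subsection{Arches and degrees}
Consider the bipartite graph whose vertices are the nodes of weight $1$ and the first coordinates $x$ of charts, taken modulo $x\mapsto\alpha x+\beta$. The theorem of Jung and van der Kulk says that it is a tree (see~\cite{Lamy}). For a fixed $x$, the nodes $(x,y;t)$ also form a tree, because the rays defined by $(x,y)$ and $(x,y-P(x))$ merge at weight $\max(1,\deg P)$. Hence $\T_\k$ is a tree.

A node of weight $\geq2$ has only one neighbor of larger weight. So the path between two nodes $v,v'$ of weight $1$ is a concatenation of \emph{arches}. An arch of \emph{height} $D\geq 2$ goes up from $(x,y;1)$ to $(x,y;D)$, and then down to $(x,y-P(x);1)$, with $\deg P=D$. We denote by $\Delta(v,v')$ the product of the heights of the arches between $v$ and $v'$.

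The group $\Aut(\A^2_\k)$ acts on $\T_\k$ by $\gamma(x,y;t)=(x\circ\gamma^{-1},y\circ\gamma^{-1};t)$. Let $v_0$ be the node of weight $1$ of the standard chart. The degree of a reduced word in the amalgamated product is the product of the degrees of its letters~\cite[Thm.~2.1]{FM}, which means that
\begin{equation}
\Delta(v_0,\gamma v_0)=\deg(\gamma).
\end{equation}
In particular, a loxodromic automorphism fixes no node, so it translates along an axis. The weights along this axis are periodic, hence the axis contains nodes of weight $1$.

\begin{rem}\label{rem:reduction}
A finite subtree of $\T_\Q$ is described by finitely many charts and changes of charts. If $p$ is large, they can all be reduced modulo $p$, and at each node the distinct parameters $s$ of~\eqref{eq:neighbors} remain distinct. So the subtree reduces to an isomorphic subtree of $\T_{\F_p}$, compatibly with any given finite set of automorphisms.
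\end{rem}

\subsection{Loxodromic and elliptic elements}
In characteristic $0$, a loxodromic automorphism of the plane preserves no algebraic curve~\cite[Prop.~4.2]{BS} and no pencil of curves (see~\cite[\S3.1]{CJ}).

\begin{lem}\label{lem:lox}
Let $g\in\Aut(\A^2_\Q)$ be loxodromic and let $P\in\Qb[x,y]$ be non-constant. Then $\dd P\wedge\dd(P\circ g)\neq0$, and the sequence $\deg(P\circ g^k)$, $k\geq 0$, is unbounded.
\end{lem}

\begin{proof}
If the wedge product vanished, $g$ would preserve the pencil formed by the components of the fibers of $P$. If the degrees were bounded, $g^*$ would have an eigenvector in $\Qb[x,y]/\Qb$, which contradicts the first assertion.
\end{proof}

We write $\dd P\wedge\dd H=\{P,H\}\,\dd x\wedge\dd y$. Note that every element of $\Aut(\A^2_\Z)$ has Jacobian determinant $\pm1$.

\begin{lem}\label{lem:ham}
Let $h\in\Aut(\A^2_\Q)$ be elliptic, of infinite order, with Jacobian determinant $\pm1$. There is a non-constant $H\in\Q[x,y]$ such that
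\begin{enumerate}[\rm(1)]
\item $\{P,H\}\in(h^*-1)\Q[x,y]$ for every $P\in\Q[x,y]$;
\item if a nontrivial power of $h$ fixes a node of weight $1$, then $H$ has degree at most $2$ in the charts of this node;
\item $\dd H$ vanishes at every periodic point of $h$.
\end{enumerate}
\end{lem}

\begin{proof}
The Zariski closure of $h^\Z$ is an algebraic group $G$ of positive dimension, defined over $\Q$ and acting on the plane (see~\cite[\S4.1]{CJ}). Let $\xi\neq0$ be a vector field in its Lie algebra, defined over $\Q$. The elements of $G$ have Jacobian determinant $\pm1$, so $\xi=\{\cdot,H\}$ for some non-constant $H$.

Every polynomial lies in a finite dimensional $G$-invariant space $W$. Since $h$ acts trivially on $W/(h^*-1)W$, so does $G$, and this gives~(1). The Zariski closure of the group generated by a nontrivial power of $h$ contains the identity component of $G$. So $\xi$ is affine in a chart where such a power is affine, and $\xi$ vanishes at the fixed points of such a power. This gives (2) and~(3).
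\end{proof}

The next lemma is the only place where the critical exponent is used.

\begin{lem}\label{lem:leaves}
Let $\Gamma$ be conjugate in $\Aut(\A^2_\Q)$ to a group as in Theorem~A. For every $M>0$ there are $R\geq2$ and a finite set $V\subset\Gamma v_0$ such that
\[
R\leq\Delta(v_0,v)<2R\quad\text{for all } v\in V,\qquad\text{and}\qquad\sum_{v\in V}\frac1{\Delta(v_0,v)}\geq M .
\]
\end{lem}

\begin{proof}
Otherwise, summing over dyadic ranges shows that $\Gamma v_0$ contains $O(R)$ nodes $v$ with $\Delta(v_0,v)\leq R$. Since $\delta(\Gamma)>1$, the stabilizer of $v_0$ in $\Gamma$ is then infinite. It consists of affine maps, and torsion subgroups of ${\sf GL}_3(\Q)$ are finite, so it contains an element $h$ of infinite order. Let $H$ be given by Lemma~\ref{lem:ham} and let $g\in\Gamma$ be loxodromic. By Lemma~\ref{lem:lox}, $H$ has degree $>2$ in the charts of $g^kv_0$ for some $k$. The nodes $h^ig^kv_0$, $i\in\Z$, are therefore distinct. They all have the same value of $\Delta(v_0,\cdot)$, a contradiction.
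\end{proof}

\section{Multiplicities of a function}\label{par:mult}

In this section, $p$ is any prime and $\psi\colon\A^2(\F_p)\to\F_p$ is a nonzero function. We attach to $\psi$ a multiplicity at each end of each edge of $\T_{\F_p}$, and we show that these multiplicities behave like a flow.

\subsection{Newton polygons}
In a chart $(x,y)$, there is a unique expression
\begin{equation}
\psi=\sum_{0\leq a,b\leq p-1}\psi_{a,b}\,x^ay^b .
\end{equation}
The pairs $(a,b)$ with $\psi_{a,b}\neq0$ are the \emph{exponents} of $\psi$. Fix $t\geq1$, and let $w_t$ be the maximum of $a+tb$ over the exponents. The integer points of the square $[0,p-1]^2$ on the line $a+tb=w_t$ are parametrized by an interval $\beta^-\leq b\leq\beta^+$. Let $(a_t^-,b_t^-)$ and $(a_t^+,b_t^+)$ be the exponents on this line with the smallest and the largest $b$. We set
\begin{equation}
N_t=\beta^+-\beta^-,\qquad u_t=\beta^+-b_t^+,\qquad l_t=b_t^--\beta^- .
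\end{equation}
Counting the steps along the line to the boundary of the square gives
\begin{align}
u_t&=\min\Big(p-1-b_t^+,\Big\lfloor \frac{a_t^+}t\Big\rfloor\Big), &
N_t-u_t&=\min\Big(b_t^+,\Big\lfloor\frac{p-1-a_t^+}t\Big\rfloor\Big),\label{eq:u}\\
l_t&=\min\Big(b_t^-,\Big\lfloor\frac{p-1-a_t^-}t\Big\rfloor\Big), &
N_t-l_t&=\min\Big(p-1-b_t^-,\Big\lfloor\frac{a_t^-}t\Big\rfloor\Big).\label{eq:l}
\end{align}
Let $f(z)=\sum_b\psi_{w_t-tb,b}\,z^b$, and let $F$ be the derivative of $f$ of order $\beta^-$. Since $\deg f=b_t^+<p$, the polynomial $F$ is nonzero, and
\begin{equation}\label{eq:degF}
\deg F=N_t-u_t .
\end{equation}

\begin{lem}\label{lem:change}
Let $y'=y-P(x)$, where $P(x)=sx^t+(\text{terms of lower degree})$ and $s\in\F_p$. The charts $(x,y)$ and $(x,y')$ give the same values of $w_t$, $N_t$ and $u_t$. The value of $l_t$ in the chart $(x,y')$ is the order of vanishing of $F$ at $s$.
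\end{lem}

\begin{proof}
Give the weight $1$ to $x$ and the weight $t$ to $y$ and $y'$, and substitute $y=y'+P(x)$. Up to terms of smaller weight, we get
\[
\sum_{j=0}^{b_t^+}\frac{f^{(j)}(s)}{j!}\,x^{w_t-tj}\,y'^{\,j}.
\]
It remains to reduce the powers of $x$ by the relation $x^p=x$, and this strictly lowers the weight of each monomial to which it applies. In the sum above, these are the monomials with $j<\beta^-$. So the terms of weight $w_t$ in the new expression of $\psi$ are those with $j\geq\beta^-$. The coefficient for $j=b_t^+$ is unchanged. The first nonzero coefficient occurs for $j=\beta^-+{\rm ord}_s(F)$, because $\deg F<p$.
\end{proof}

\subsection{Multiplicities}
A change $(x,y)\mapsto(\alpha x+\beta,\alpha'y)$ only rescales the coefficients of maximal weight. When $t=1$, exchanging $x$ and $y$ preserves $w_1$ and $N_1$, and it exchanges $u_1$ and $l_1$. Together with Lemma~\ref{lem:change}, this shows that $N_t$ depends only on the node $\nu=(x,y;t)$. We denote it by $N_\nu$. At a node $v$ of weight $1$, $w_1$ is the \emph{degree} $\deg_v(\psi)$ of $\psi$, and
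\begin{equation}\label{eq:N}
N_v=\min\big(\deg_v(\psi),\ 2p-2-\deg_v(\psi)\big).
\end{equation}

Let $e$ be the edge from $\nu=(x,y;t)$ to $\nu'=(x,y;t+1)$. Its \emph{multiplicities} are
\begin{equation}
\mu_\nu(e)=u_t,\qquad\mu_{\nu'}(e)=l_{t+1}.
\end{equation}
They do not depend on the chart that defines $e$. For $u_t$ this is Lemma~\ref{lem:change}, and for $l_{t+1}$ it is the same lemma at weight $t+1$, with $s=0$.

\begin{lem}\label{lem:node}
At every node $\nu$, we have $\sum_{e\ni\nu}\mu_\nu(e)\leq N_\nu$.
\end{lem}

\begin{proof}
Write $\nu=(x,y;t)$. The edge to $(x,y;t+1)$ has multiplicity $N_\nu-\deg F$, by~\eqref{eq:degF}. The edge with parameter $s$ in~\eqref{eq:neighbors} has multiplicity ${\rm ord}_s(F)$, by Lemma~\ref{lem:change} (followed by the exchange of the coordinates when $t=1$). Finally, $\sum_s{\rm ord}_s(F)\leq\deg F$.
\end{proof}

\subsection{The flow inequality}
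For an edge $e$ oriented from $\nu$ to $\nu'$, set
\begin{equation}
\out(e)=\mu_\nu(e),\qquad\inn(e)=N_{\nu'}-\mu_{\nu'}(e).
\end{equation}
Lemma~\ref{lem:node} says that $\inn(e)$ is at least the sum of $\out(e')$ over the edges $e'$ that continue $e$ without backtracking. Set $\rho(e)=1$ if the weight increases along $e$, and $\rho(e)=(t+1)/t$ if it decreases from $t+1$ to $t$. The product of the $\rho(e)$ along an arch is its height.

\begin{lem}\label{lem:edge}
Every oriented edge satisfies $\inn(e)\leq\rho(e)\,\out(e)+1$. If the weight increases along $e$, then $\inn(e)\leq\out(e)$.
\end{lem}

\begin{proof}
Let $e$ join $(x,y;t)$ and $(x,y;t+1)$. Put $(a,b)=(a_t^+,b_t^+)$ and $(a',b')=(a_{t+1}^-,b_{t+1}^-)$. By maximality,
\[
a+tb\geq a'+tb'\qquad\text{and}\qquad a'+(t+1)b'\geq a+(t+1)b .
\]
Hence $b'\geq b$ and $a'\leq a$. Formulas~\eqref{eq:u} and~\eqref{eq:l} now give $N_{t+1}-l_{t+1}\leq u_t$, which is the inequality for the increasing orientation. They also give
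\[
N_t-u_t\leq\frac{t+1}t\,\min\Big(b',\frac{p-1-a'}{t+1}\Big)\leq\frac{t+1}t\Big(l_{t+1}+\frac t{t+1}\Big),
\]
which is the inequality for the decreasing orientation.
\end{proof}

\begin{pro}\label{pro:flow}
Consider a finite subtree with $E$ edges, oriented away from a root $v_0$ of weight $1$. Suppose that its terminal nodes form a set $V$ of nodes of weight $1$, and let $e_v$ be the edge that ends at $v\in V$. Then
\[
\sum_{v\in V}\frac{\inn(e_v)}{\Delta(v_0,v)}\leq N_{v_0}+E .
\]
\end{pro}

\begin{proof}
Let $\rho(\nu)\geq1$ be the product of the $\rho(e)$ along the path from $v_0$ to $\nu$, so that $\rho(v)=\Delta(v_0,v)$ for $v\in V$. For an edge $e$ from $\nu$ to $\nu'$, Lemma~\ref{lem:edge} gives
\[
\inn(e)/\rho(\nu')\leq\out(e)/\rho(\nu)+1 .
\]
Add these inequalities, and apply Lemma~\ref{lem:node} at the root and at each non-terminal node.
\end{proof}

\subsection{Growth of the degree}
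Along a path that starts with a small multiplicity, the degree of $\psi$ must increase.

\begin{lem}\label{lem:arch}
Consider an arch of height $D$ from $v$ to $v'$, and let $\eta=\out(e)$ for its first edge $e$. Then
\[
\deg_{v'}(\psi)\geq\deg_v(\psi)+\tfrac12N_v-D(\eta+1).
\]
\end{lem}

\begin{proof}
Write $v=(x,y;1)$, $v'=(x,y';1)$, $d=\deg_v(\psi)$ and $d'=\deg_{v'}(\psi)$. Let $(a,b)=(a_1^+,b_1^+)$ in the chart $(x,y)$. Then $a+b=d$, and $\min(b,p-1-a)=N_v-\eta$ by~\eqref{eq:u}. Let $(a',b')=(a_D^-,b_D^-)$ in the chart $(x,y')$. Since $w_D$ is the same in both charts,
\[
a'+Db'\geq a+Db,\qquad d'\geq a'+b' .
\]
By Lemmas~\ref{lem:node} and~\ref{lem:edge}, $\out(\cdot)$ is at most $\eta$ on the ascending edges of the arch and on its first descending edge. Thus $l_D\leq\eta$ in the chart $(x,y')$, and~\eqref{eq:l} leaves two cases.

If $b'\leq\eta$, then $d'\geq d+(D-1)(b-b')\geq d+N_v-D\eta$.

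If $p-1-a'<D(\eta+1)$, then $a'-a\geq N_v-\eta-D(\eta+1)$. Since $D(a'+b')\geq Dd+(D-1)(a'-a)$, we obtain
\[
d'\geq d+\frac{D-1}D\big(N_v-\eta-D(\eta+1)\big)\geq d+\tfrac12N_v-D(\eta+1).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:path}
Consider a path with $\ell\geq2$ edges between two nodes $v$ and $v'$ of weight $1$, and let $\eta=\out(e)$ for its first edge $e$. Then
\[
\deg_{v'}(\psi)\geq\deg_v(\psi)+\tfrac12N_v-\ell^22^\ell(\eta+1).
\]
\end{lem}

\begin{proof}
Since $\rho\leq2$, Lemmas~\ref{lem:node} and~\ref{lem:edge} show that $\out(\cdot)+1$ at most doubles from one edge to the next. So it is bounded by $2^\ell(\eta+1)$ along the path. There are at most $\ell$ arches, each of height at most $\ell$. Apply Lemma~\ref{lem:arch} to each of them, and keep the nonnegative term $\frac12N$ only for the first.
\end{proof}

\section{A general growth result}\label{par:growth}

Let $\Gamma$ be as in Theorem~A, and fix a loxodromic element $g\in\Gamma$. After a conjugacy in $\Aut(\A^2_\Q)$, we may assume that $v_0$ is on the axis of $g$. This conjugacy has good reduction at every large prime, so it does not affect Theorem~A. We make this assumption in this section and the next one. For a function $\psi$ on $\A^2(\F_p)$, we write $\deg(\psi)=\deg_{v_0}(\psi)$. Note that $\deg_{\gamma v_0}(\psi)=\deg(\psi\circ\gamma)$.

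\begin{thmB}
There are a finite set $S\subset\Gamma$, containing the identity, and a constant $C$ with the following property. For every large prime $p$ and every nonzero function $\psi\colon\A^2(\F_p)\to\F_p$,
\[
\min\big(\deg(\psi),\,2p-2-\deg(\psi)\big)\leq C+6\max_{\gamma,\gamma'\in S}\big|\deg(\psi\circ\gamma)-\deg(\psi\circ\gamma')\big| .
\]
\end{thmB}

\begin{proof}
The paths from $v_0$ to $gv_0$ and to $g^{-1}v_0$ have the same number $\ell$ of edges, and their first edges are distinct. Set $K=\ell^22^\ell$, and let $V$ be given by Lemma~\ref{lem:leaves} with $M=4K$. An arch has height at least $2$, so no element of $V$ lies on the path from $v_0$ to another one. Thus $V$ is the set of terminal nodes of the subtree spanned by $v_0$ and $V$. Let $E$ be the number of edges of this subtree.

For each $v\in V$, choose $\gamma_v\in\Gamma$ with $\gamma_vv_0=v$. Let $S$ consist of the identity, the $\gamma_v$ and the $\gamma_vg^{\pm1}$. By Remark~\ref{rem:reduction}, the subtree spanned by $Sv_0$ reduces faithfully modulo every large prime $p$.

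Fix such a prime and a nonzero function $\psi$. Denote by $n=N_{v_0}$ the left-hand side of the inequality to be proved, and by $\omega$ the maximum on its right-hand side. By Proposition~\ref{pro:flow}, some $v\in V$ satisfies
\[
\inn(e_v)\leq\frac{n+E}{4K}.
\]
One of the two paths from $v$ to $\gamma_vg^{\pm1}v_0$ does not start by backtracking along $e_v$. Its first edge $e$ satisfies $\out(e)\leq\inn(e_v)$, by Lemma~\ref{lem:node}. Moreover $N_v\geq n-\omega$, by~\eqref{eq:N}. Lemma~\ref{lem:path} then gives
\[
\omega\geq\frac{n-\omega}2-\frac{n+E}4-K ,
\]
that is, $n\leq6\omega+E+4K$.
\end{proof}

\section{Decomposition into orbits}

We now prove Theorem~A. For a function $\psi$ on $\A^2(\F_p)$ and a polynomial $P\in\F_p[x,y]$, define the \emph{moment}
\begin{equation}
m_\psi(P)=\sum_{z\in\A^2(\F_p)}\psi(z)P(z).
\end{equation}

\begin{lem}\label{lem:moments}
If $\deg(\psi)=2p-2-k$, then $m_\psi$ vanishes on the polynomials of degree $<k$, and it does not vanish on some monomial of degree $k$.
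\end{lem}

\begin{proof}
The sum of $x^iy^j$ over $\A^2(\F_p)$ is $1$ if $i$ and $j$ are positive multiples of $p-1$, and is $0$ otherwise. This gives the first assertion. Let $(a,b)$ be an exponent of $\psi$ with $a+b=\deg(\psi)$. Only exponents $(a',b')$ with $a'\geq a$ and $b'\geq b$ can contribute to $m_\psi(x^{p-1-a}y^{p-1-b})$. So this moment equals $\psi_{a,b}$.
\end{proof}

Let $B\subset\Q[x,y]$ be the $\Gamma$-invariant subspace spanned by the polynomials $P\circ\gamma-P$, for $P\in\Q[x,y]$ and $\gamma\in\Gamma$. Its codimension is $\kappa$. We shall use the following observation.

\begin{rem}\label{rem:coboundary}
Let $Q\in B\cap\Z[x,y]$. Write it as a finite sum $\sum_j(P_j\circ\gamma_j-P_j)$. If $p$ is large, this identity can be reduced modulo $p$. Hence $m_\varphi(Q)=0$ for every $\Gamma$-invariant function $\varphi$ on $\A^2(\F_p)$.
\end{rem}

\noindent{\bf Step 1}.-- \emph{Assertions (1) and (2).}

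\smallskip

The number of orbits is the dimension of the space of invariant functions $\varphi\colon\A^2(\F_p)\to\F_p$. Let $C$ be the constant of Theorem~B, let $W$ be the space of polynomials of degree $\leq C$ in $\Q[x,y]$, and let $r$ be the codimension of $W\cap B$ in $W$. Then $r$ is finite and $r\leq\kappa$.

Apply Remark~\ref{rem:coboundary} to a basis of the saturated lattice $W\cap B\cap\Z[x,y]$. For large $p$, it shows that the restriction of $m_\varphi$ to the polynomials of degree $\leq C$ lies in a fixed space of dimension $r$.

Suppose that this restriction vanishes and that $\varphi\neq0$. By Lemma~\ref{lem:moments}, $2p-2-\deg(\varphi)>C$. Theorem~B then gives $\deg(\varphi)\leq C$. If $p>C\deg(g)$, the relation $\varphi\circ g=\varphi$ is an equality of polynomials. By Lemma~\ref{lem:lox}, the linear system $P\circ g=P$, $\deg P\leq C$, has only constant solutions over $\Q$, hence also modulo every large prime. So $\varphi$ is constant.

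Thus there are at most $1+r$ orbits for large $p$. This proves (2), and also (1), since only finitely many primes remain.

\medskip

From now on, $\Gamma$ contains an elliptic element $h$ of infinite order.

\medskip

\noindent{\bf Step 2}.-- \emph{The set $Z$ is finite, and $B$ contains a $\Gamma$-invariant ideal $J$ whose zero set is $Z$.}

\smallskip

We use the tangency locus of the conjugates of a vector field, as in~\cite[\S6]{CJ}. Let $H$ be given by Lemma~\ref{lem:ham}. Let $\Omega^1$ be the module of polynomial $1$-forms, and let $\mathcal M$ be the submodule generated by the forms $\dd(H\circ\gamma)$, $\gamma\in\Gamma$. For every polynomial $P$, we have
\[
\{P,H\circ\gamma\}=\pm\{P\circ\gamma^{-1},H\}\circ\gamma\in B ,
\]
by Lemma~\ref{lem:ham}(1). Therefore
\begin{equation}\label{eq:dM}
\dd\mathcal M\subset B\,\dd x\wedge\dd y .
\end{equation}

The support $Z'$ of $\Omega^1/\mathcal M$ is Zariski closed and $\Gamma$-invariant. It is not the whole plane, by Lemma~\ref{lem:lox}, and $g$ preserves no curve. So $Z'$ is finite, and hence $Z'\subset Z$. Conversely, all the forms $\dd(H\circ\gamma)$ vanish at the points of $Z$, by Lemma~\ref{lem:ham}(3). Thus $Z=Z'$.

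Let $\mathfrak m$ be the ideal of $Z$, choose $N\geq 1$ with $\mathfrak m^N\Omega^1\subset\mathcal M$, and set $J=\mathfrak m^N$. This ideal is $\Gamma$-invariant. To check that $J\subset B$, we may extend the scalars to $\Qb$. Let $P\in J$, and let $\theta$ be a primitive of $P\,\dd x\wedge\dd y$. For each $z\in Z$, radial integration from $z$ gives another primitive $\theta_z$, which vanishes to order at least $N$ at $z$. Write $\theta-\theta_z=\dd Q_z$, and choose a polynomial $Q$ that has the same Taylor expansion as $Q_z$ up to order $N$ at each $z\in Z$. Then $\theta-\dd Q$ lies in $J\Omega^1\subset\mathcal M$, and~\eqref{eq:dM} shows that $P\in B$.

\medskip

\noindent{\bf Step 3}.-- \emph{Assertion (3).}

\smallskip

Let $Q_1,\dots,Q_q\in\Z[x,y]$ generate $J$. For large $p$, their common zero set in $\A^2(\F_p)$ is the invariant set $Z(\F_p)$. For each $\gamma$ in the finite set $S$ of Theorem~B, the polynomials $Q_i\circ\gamma$ also generate $J$. So each of the two families is a combination of the other one, with polynomial coefficients of degree at most some constant $L$. These relations can be reduced modulo every large prime.

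Let $\varphi$ be the indicator function of an orbit that is disjoint from $Z(\F_p)$. The functions $\varphi Q_i$ are not all zero. For $\gamma\in S$, set
\[
d_\gamma=\max_i\,\deg\big((\varphi Q_i)\circ\gamma\big)=\max_i\,\deg\big(\varphi\cdot(Q_i\circ\gamma)\big),
\]
where $\deg(0)=-\infty$. Multiplication by a polynomial $P$ increases the degree of a function by at most $\deg P$. Hence $|d_\gamma-d_{\id}|\leq L$.

For each $\gamma$, the vectors $\lambda\in\F_p^q$ such that $\deg((\varphi\sum_i\lambda_iQ_i)\circ\gamma)<d_\gamma$ form a proper subspace. If $p>|S|$, these subspaces do not cover $\F_p^q$. Choose $\lambda$ outside all of them, and apply Theorem~B to $\psi=\varphi\sum_i\lambda_iQ_i$. With $C'=C+12L$, we get
\[
d_{\id}\leq C'\qquad\text{or}\qquad 2p-2-d_{\id}\leq C' .
\]

In the second case, Lemma~\ref{lem:moments} provides $a,b,i$ with $a+b\leq C'$ and $m_\varphi(x^ay^bQ_i)\neq0$. But these finitely many polynomials $x^ay^bQ_i$ lie in $J\subset B$. For large $p$, this contradicts Remark~\ref{rem:coboundary}.

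So each $\varphi Q_i$ is given by a polynomial $F_i$ of degree at most $C'$. Since $\varphi^2=\varphi$, the polynomials $F_i(F_j-Q_j)$ vanish on $\A^2(\F_p)$. Their degrees are bounded, so they are zero when $p$ is large. Some $F_i$ is nonzero, hence $F_j=Q_j$ for all $j$. This means that $\varphi=1$ outside $Z(\F_p)$, and Theorem~A is proved. \qed

\section{From $\F_p$ to $\Z_p$}\label{par:padic}

We return to the original coordinates. Let $h\in\Aut(\A^2_\Z)$ be elliptic of infinite order. Its iterates have bounded degree, so $h$ has finite order in $\Aut(\A^2_{\Z/p^e\Z})$ for every $e\geq 1$. We say that $p$ is a \emph{Wieferich prime} for $h$ if this order is the same for $e=1$ and $e=2$.

\begin{thmC}
Let $\Gamma\subset\Aut(\A^2_\Z)$ contain a loxodromic element and an elliptic element $h$ of infinite order. Let $U_p\subset\A^2(\Z_p)$ be the set of points whose reduction is not in $Z(\F_p)$. If $p$ is large and is not a Wieferich prime for $h$, then every $\Gamma$-orbit in $U_p$ is dense in $U_p$.
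\end{thmC}

\begin{proof}
Let $g\in\Gamma$ be loxodromic, and let $E=1+\max_i\deg(h^i)$. In the projective space of polynomials $H$ of degree $\leq E$ without constant term, the equation $\dd H\wedge\dd(H\circ g)=0$ has no solution over $\Qb$, by Lemma~\ref{lem:lox}. So it has none modulo any large prime.

Let $T$ be the order of $h$ modulo $p$, and write
\[
f_1=h^T=\id+p\,\xi_1,\qquad f_2=g^{-1}h^Tg=\id+p\,\xi_2 .
\]
By hypothesis, $\xi_1$ is nonzero modulo $p$. The Jacobian determinant of $f_1$ is $1$, so the divergence of $\xi_1$ vanishes modulo $p$. Thus, for $p>E$, the reduction of $\xi_1$ has a Hamiltonian $H$ of degree $\leq E$, and the reduction of $\xi_2$ has Hamiltonian $\pm H\circ g$. It follows that $\det(\xi_1,\xi_2)$ reduces to a nonzero polynomial of bounded degree. For large $p$, it does not vanish at some point $\bar z\in\A^2(\F_p)\setminus Z(\F_p)$.

The rest is the elementary form of the Bell--Poonen argument (see~\cite[\S2]{CJ}). If $f=\id+p^e\xi$ with $e\geq1$, then
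\[
f^i\equiv\id+ip^e\xi+\binom i2p^{2e}\,D\xi\cdot\xi\pmod{p^{3e}} .
\]
As $p$ is odd, induction gives $f_k^{p^j}\equiv\id+p^{j+1}\xi_k\pmod{p^{j+2}}$ for $k=1,2$ and $j\geq0$. Let $z$ and $z'$ reduce to $\bar z$ and be congruent modulo $p^{j+1}$. Then a suitable product $f_1^{n_1p^j}f_2^{n_2p^j}$ maps $z$ to $z'$ modulo $p^{j+2}$. So an orbit that meets the residue disk of $\bar z$ is dense in it. We conclude with Theorem~A(3).
\end{proof}

\begin{rem}\label{rem:unipotent}
Suppose that $h^*$ is not semisimple on $\Q[x,y]$. Then $h$ has only finitely many Wieferich primes. Indeed, let $A$ be the matrix of $h^*$ on a saturated invariant lattice of finite rank in $\Z[x,y]$ that contains $x$ and $y$. Then $h\equiv\id$ modulo $p^e$ if and only if $A\equiv1$ modulo $p^e$. Let $A=A_sA_u$ be its Jordan decomposition. For large $p$, the order of $A$ modulo $p$ is $T=pT_s$, where $T_s$ is the order of $A_s$ and is prime to $p$. Hence $A^T\equiv1+T\log A_u\not\equiv1\pmod{p^2}$.

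If moreover $Z$ is empty, there is a single orbit closure in $\A^2(\Z_p)$ for large $p$, and there are finitely many for each other prime by~\cite[Thm.~A]{CJ}. So the question of Cantat and Jang has a positive answer for these groups.
\end{rem}

\begin{eg}
For $h(x,y)=(2x+y,x+y)$, the odd Wieferich primes are the Wall--Sun--Sun primes. None is known.
\end{eg}

\section{Two H\'enon maps}\label{par:henon}

Let $c$ be an integer, and set
\begin{equation}
g(x,y)=(y+x^2+c,-x),\qquad h_0(x,y)=(2x+y,x+y),\qquad g'=h_0gh_0^{-1}.
\end{equation}
The group $\Gamma_c=\langle g,g'\rangle$ is free, its nontrivial elements are loxodromic, and $\delta(\Gamma_c)=\log3/\log2$. For $c=5$, the following statement was observed numerically for $p<10^4$ in~\cite[\S9.1.4]{CJ}.

\begin{thmD}
Let $p\geq5$ be a prime. If $p$ does not divide $c$, then $\Gamma_c$ acts transitively on $\A^2(\F_p)$. If $p$ divides $c$, the orbits are the origin and its complement. Moreover, $\Gamma_5$ acts transitively on $\A^2(\F_2)$ and on $\A^2(\F_3)$.
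\end{thmD}

\begin{proof}
In the chart $(X,Y)=(x-y,2y-x)$, the map $g'$ is given by the same formula as $g$ in the chart $(x,y)$. Let $p\geq5$ and let $\varphi$ be a nonzero invariant function. Write $d=\deg(\varphi)$, $k=2p-2-d$, $n=\min(d,k)$ and $m=m_\varphi$, in the standard chart.

\smallskip

\noindent{\bf Step 1}.-- \emph{We have $n\in\{0,1,2,4\}$.}

The linear forms $x,y,X,Y$ are pairwise non-proportional. Taken as first coordinates, they define four edges at $v_0$, whose multiplicities satisfy
\[
\mu_x+\mu_y+\mu_X+\mu_Y\leq n
\]
by Lemma~\ref{lem:node}. An arch of height $2$ joins $v_0$ to $v'=(x\circ g,y\circ g;1)=(x,y+x^2+c;1)$. Its first edge has multiplicity $\mu_x$ at $v_0$. Since $x=-y\circ g$ and $\varphi$ is invariant, its second edge has multiplicity $\mu_y$ at $v'$, and $N_{v'}=n$. Lemmas~\ref{lem:node} and~\ref{lem:edge}, applied in both directions, give
\[
n-\mu_y\leq2\mu_x+1,\qquad n-\mu_x\leq2\mu_y+1 .
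\]
So $\mu_x+\mu_y\geq\lceil(2n-2)/3\rceil$, and the same holds for $\mu_X+\mu_Y$. Hence $2\lceil(2n-2)/3\rceil\leq n$, which proves the claim.

\smallskip

\noindent{\bf Step 2}.-- \emph{If $d=n$, then $d=0$.}

Suppose that $d=n\geq1$. As $d\leq p-1$, the four multiplicities are the exponents of $x,y,X,Y$ in the factorization of the leading form of $\varphi$. Since $d\leq4$, one of them is at most $1$ and is less than $d$. Say it is $\mu=\mu_x$; the other cases are the same, with $g^{-1}$, $g'$ or $g'^{-1}$ in place of $g$. Then $(\mu,d-\mu)$ is the only exponent of $\varphi$ that maximizes $a+2b$. In the chart $(x,y+x^2+c)$, it produces the exponent $(\mu+2,d-\mu-1)$, because $\mu+2\leq p-1$ and $0<d-\mu<p$. So $\deg_{v'}(\varphi)>d$, which contradicts the invariance of $\varphi$.

\smallskip

\noindent{\bf Step 3}.-- \emph{We have $c\,m(1)=0$. If $m(1)=0$, then $\varphi$ is constant.}

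The relation $m(P\circ g)=m(P)$, for $P=y$, $y^2$ and $x$, gives
\[
m(x+y)=0,\qquad m(x^2)=m(y^2),\qquad m(x)=m(y)+m(x^2)+c\,m(1).
\]
The same relations hold for $X$ and $Y$. Since $X+Y=y$, we get $m(x)=m(y)=0$, and then
\[
m(x^2)=m(y^2)=m(X^2)=m(Y^2)=-c\,m(1).
\]
The identity $2X^2-Y^2=x^2-2y^2$ now gives $2c\,m(1)=0$. Therefore all the moments of degree $1$ and $2$ vanish.

Suppose that $m(1)=0$ and that $\varphi$ is not constant. By Steps~1 and~2 and Lemma~\ref{lem:moments}, we have $k=4$, so $m$ vanishes in degree $\leq3$. Invariance applied to $x^2$ and $y^4$ gives $m(x^4)=m(y^4)=0$, and likewise $m(X^4)=m(Y^4)=0$. Applied to $x^2y$ and $xy^3$, it gives
\[
m(x^5)=-2m(x^3y),\qquad m(xy^3)=-m(x^3y)-m(x^5).
\]
So $m(x^3y)$ and $m(xy^3)$ have a common value $\alpha$. With $\beta=m(x^2y^2)$, we find
\[
0=m(X^4)=6\beta-8\alpha,\qquad0=m(Y^4)=24\beta-40\alpha .
\]
Since $p\geq5$, we get $\alpha=\beta=0$. Thus $m$ vanishes in degree $4$, in contradiction with Lemma~\ref{lem:moments}.

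\smallskip

\noindent{\bf Step 4}.-- \emph{Conclusion.}

If $p\nmid c$, Step~3 shows that every invariant function is constant. If $p\mid c$, the origin is fixed. Subtracting $m(1)$ times its indicator function, we see that every invariant function is constant outside the origin.

Now let $c=5$. The cycles of $g'$ are the images of those of $g$ under $h_0$. Modulo $2$, the map $g$ fixes $(1,1)$ and permutes the other three points cyclically, while $g'$ fixes only $(1,0)$. Modulo $3$, the cycles of $g$ are
\[
O_1=\{(0,0),(2,0),(0,1)\},\qquad O_2=\{(1,0),(0,2)\},\qquad O_3=\{1,2\}^2 .
\]
The set $h_0(O_1)$ meets $O_1$ and $O_3$, and $h_0(O_3)$ meets $O_1$ and $O_2$. In both cases the action is transitive.
\end{proof}

\section{Open questions}\label{par:open}

\subsection{Small critical exponents}
The proof of Theorem~B needs finite subtrees over which the sum in Lemma~\ref{lem:leaves} is arbitrarily large. It gives nothing for groups with $\delta(\Gamma)<1$, such as the one generated by high powers of the maps $g$ and $g'$ of Section~\ref{par:henon}. For purely loxodromic groups with $\delta(\Gamma)>1$, Theorem~A bounds the number of orbits but does not describe them in general.

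\begin{que}
If $\Gamma$ is as in Theorem~A, does $B$ always contain an ideal of finite codimension?
\end{que}

A positive answer would extend Assertion~(3) to all these groups. Indeed, the largest ideal contained in $B$ is $\Gamma$-invariant, and Step~3 of the proof of Theorem~A uses nothing else.

\subsection{Higher powers of $p$}
For the groups of Assertion~(3), a finite orbit in $\A^2(\Z_p)$ forces the existence of infinitely many orbit closures~\cite[Thm.~A]{CJ}. So the question of Cantat and Jang has to be asked for groups without finite orbits. It remains open at the Wieferich primes of a semisimple element $h$, and for purely loxodromic groups.

\begin{que}
Does $\Gamma_5$ act transitively on $\A^2(\Z/p^2\Z)$ for every large prime $p$?
\end{que}

\end{document}
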